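\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,cite}
\usepackage[margin=2.2cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\e}{\mathrm{e}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ee}{\mathfrak{e}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\B}{\mathrm{B}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\av}[1]{\langle\!\langle #1\rangle\!\rangle}
\newcommand{\pt}[1]{\medskip\noindent\underline{#1:}}

\begin{document}

\title{Preparation of Low-temperature States of the\\
Sachdev--Ye--Kitaev Model in Bounded Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a quantum circuit of polynomial size reaches a fraction
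$1-\epsilon$ of the ground state energy of the Sachdev--Ye--Kitaev model,
for every $\epsilon>0$ and every even interaction order. The algorithms of
\cite{HO,BCD} guarantee some constant fraction. More generally, at every
positive temperature we prepare a state whose relative entropy to the Gibbs
state is at most $\epsilon$ per fermion. The preparation time and all
control parameters are independent of the system size and of the disorder.
We combine the Laplace expansion of Pfaffians with a bound on complex-time
correlations, due to the Hadamard three-line theorem, to identify the
large-size dynamics. We then show that this dynamics has no traps.
\end{abstract}

\section{Introduction}

The Sachdev--Ye--Kitaev (SYK) model \cite{SY,Kitaev,MS} describes $N$
Majorana fermions with random $q$-body interactions. It has become a test
case for quantum optimization. Its ground state energy is of order $N$
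\cite{FTW,HO}, and quasi-free states reach only a vanishing fraction of it
\cite{HTS,HO}. In 2022, Hastings and O'Donnell \cite{HO} gave a
polynomial-time quantum algorithm that reaches a constant fraction for
$q=4$. In 2024, a dissipative algorithm with a constant ratio for each $q$
was obtained in \cite{BCD}. In the same year, Anschuetz, Chen, Kiani and
King \cite{ACKK} showed that the quenched and annealed free energies agree,
and suggested that the low-temperature phase is easy for quantum computers.
Several preparation schemes are supported by large-$N$ heuristics or
numerics. See, e.g., \cite{MM,Schuster,Gupta}.

These works leave two questions open: (a) Can the approximation ratio be
brought \emph{arbitrarily close to one} in polynomial time, at fixed $q$?
(b) Can thermal equilibrium be reached efficiently at \emph{every} positive
temperature? The guarantees of \cite{HO,BCD} come from one short step away
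from a state of zero energy. Questions (a) and (b) require control over long
evolutions, as well as a reason why such evolutions cannot get stuck.

We answer (a) positively in Corollary \ref{cor}, and (b) in the sense of the
relative entropy per fermion in Theorem \ref{main}. Our starting point is
the method used by Aza, Bru and de Siqueira Pedra \cite{ABP} for
localization of quasi-free fermions. One expands a complex-time Pfaffian
along one row and bounds what remains by the Hadamard three-line theorem,
\emph{uniformly in the number of fields} (Section \ref{sec:bounds}). Here,
this uniformity closes the infinite hierarchy of correlation functions at
arbitrary times and temperatures (Sections \ref{sec:dyn} and \ref{sec:eq}).
The absence of traps is proven in Section \ref{sec:traps}.

\section{Preparation of Low-temperature States}

\subsection{Setup of the Problem and Main Results}

\noindent\underline{(i):} Fix an even integer $q\geq4$. For even $N$, let
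$\psi_1,\ldots,\psi_N$ be self-adjoint matrices of size $2^{N/2}$ with
$\psi_j\psi_l+\psi_l\psi_j=2\delta_{jl}$. For $I=\{j_1<\cdots<j_q\}$, put
$\Gamma_I\doteq i^{q/2}\psi_{j_1}\cdots\psi_{j_q}$. The SYK Hamiltonian is
\begin{equation}
H\doteq\frac{\sigma}{2}\sum_{|I|=q}g_I\Gamma_I,\qquad
\sigma^2\doteq\frac{(q-1)!}{N^{q-1}}, \label{H}
\end{equation}
where the $g_I$ are independent standard Gaussian variables, with
expectation $\mathbb{E}$. We write $\tr\doteq2^{-N/2}\Tr$ and
$\rho_\beta\doteq\e^{-\beta H}/\Tr\e^{-\beta H}$. The entropy is
$S(\rho)\doteq-\Tr\rho\ln\rho$ and the relative entropy is
$S(\rho|\rho_\beta)\doteq\Tr\rho(\ln\rho-\ln\rho_\beta)$.

\pt{(ii)} We attach $r\geq0$ auxiliary fermionic modes to each site $j$. Let
$\hh$ be the real Hilbert space with scalar product $(\cdot,\cdot)$ and
orthonormal basis $\ee,v_1,v_1',\ldots,v_r,v_r'$. The self-adjoint fields
$\B_j(\varphi)$ are linear in $\varphi\in\hh$ and satisfy
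\[
\B_j(\varphi)\B_l(\varphi')+\B_l(\varphi')\B_j(\varphi)
=2\delta_{jl}(\varphi,\varphi'),\qquad \B_j(\ee)=\psi_j.
\]
The occupation number of mode $k$ at site $j$ is
$\frac12(1+i\B_j(v_k)\B_j(v_k'))$. In the initial state $\omega_0$, the SYK
system is maximally mixed and the modes are occupied independently, mode $k$
with probability $n_k\in(0,1)$. This state is quasi-free.

\pt{(iii)} A \emph{protocol} $P$ consists of $r$, $n_1,\ldots,n_r$ and a
finite sequence of unitaries of two kinds:
\[
\text{\emph{evolutions} }\ \e^{-itH},\ t\in\mathbb{R};\qquad
\text{\emph{pulses} }\ \prod_{j=1}^N\exp\Big(\frac12\psi_j\B_j(\xi)\Big),
\ \xi\in\hh,\ \xi\perp\ee.
\]
None of the parameters $r,n_k,t,\xi$ may depend on $N$ or on the disorder.
Applying the sequence to $\omega_0$ and discarding the auxiliary modes gives
a density matrix $\rho_P$ of the SYK system.

\pt{(iv)} For kernels $G$ on $\mathbb{R}^2$, consider the Schwinger--Dyson
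equation in its real-time form
\begin{equation}
\re G(t,s)=1-\int_s^t\dd x\int_s^x\dd y\,
\re\big[G(x,y)^{q-1}\big]\re G(y,s),\qquad s\leq t. \label{SD}
\end{equation}
A probability measure $\nu$ on $\mathbb{R}$ is a \emph{thermal solution} at
inverse temperature $\beta>0$ if
\begin{equation}
\nu(-\dd\omega)=\e^{-\beta\omega}\nu(\dd\omega) \label{KMS}
\end{equation}
and $G(t,s)=\int\e^{-i\omega(t-s)}\nu(\dd\omega)$ solves (\ref{SD}). There
is exactly one thermal solution $\nu_\beta$, by Theorem \ref{eq} and Lemma
\ref{unique}. Its second moment is $1$, as is seen from (\ref{SD}) for
$t\downarrow s$. We set
\[
E_\beta\doteq-\frac1{2q}\int\omega\,\nu_\beta(\dd\omega)<0,\qquad
p(\beta)\doteq-\int_0^\beta E_b\,\dd b.
\]

\begin{theorem}\label{main}\mbox{}\newline
For all $\beta,\epsilon>0$, there is a protocol $P$ such that
\[
\limsup_{N\to\infty}\frac1N\,\mathbb{E}\,S(\rho_P|\rho_\beta)\leq\epsilon.
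\]
\end{theorem}

\begin{proof}
We have
\[
S(\rho_P|\rho_\beta)=\ln\tr\e^{-\beta H}+\beta\Tr\rho_PH
-\Big(S(\rho_P)-\frac N2\ln2\Big).
\]
By Jensen's inequality and Theorems \ref{dyn} and \ref{eq}, the upper limit
is at most $p(\beta)+\beta\mathsf{E}(P)-\mathsf{S}(P)$, with $\mathsf{E}$
and $\mathsf{S}$ defined in (\ref{ES}). The infimum of this quantity over
$P$ is zero, by Corollary \ref{opt}.
\end{proof}

\begin{corollary}\label{cor}\mbox{}\newline
For every $\epsilon\in(0,1)$, there is a quantum algorithm which, given the
couplings $g_I$, prepares a state $\rho$ with
\[
\Tr\rho H\leq(1-\epsilon)\lambda_{\min}(H)
\]
with probability tending to one over the disorder as $N\to\infty$. It uses
at most $CN$ qubits and $CN^{2q+2}$ one- and two-qubit gates, where $C$
depends only on $q$ and $\epsilon$.
\end{corollary}

\begin{proof}
Note that $\e^{-\beta\lambda_{\min}}\leq2^{N/2}\tr\e^{-\beta H}$. By Theorem
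\ref{eq} and Markov's inequality, $\lambda_{\min}\geq-N(p(\beta)+1)/\beta$
with probability tending to one. Since $H$ and $-H$ have the same law,
$\|H\|=\mathcal{O}(N)$ with probability tending to one as well. By Corollary
\ref{opt} and $\mathsf{S}\leq0$, some protocol satisfies
$\mathsf{E}(P)<-(p(\beta)-1)/\beta$. Moreover,
$N^{-1}\Tr\rho_PH\to\mathsf{E}(P)$ in probability, by Theorem \ref{dyn}. The
function $p$ is convex, by Theorem \ref{eq}, and strictly increasing. We can
therefore choose $\beta$ with $(p(\beta)-1)/(p(\beta)+1)>1-\epsilon/2$.

It remains to implement $P$ up to a small, $N$-independent error in operator
norm. After a Jordan--Wigner transformation, $\omega_0$ is a random
computational basis state, and the exponential of one monomial in the fields
costs $\mathcal{O}(N)$ gates. A pulse is a product of $N$ such exponentials.
The Lie--Trotter formula with $L$ rounds approximates $\e^{-itH}$ within
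$t^2\Lambda^2/L$, where $\Lambda\doteq\sigma\sum_I|g_I|$ is
$\mathcal{O}(N^{(q+1)/2})$ with probability tending to one. Hence
$\mathcal{O}(N^{q+1})$ rounds of $\mathcal{O}(N^{q+1})$ gates suffice.
\end{proof}

Three comments on the scope of these results and on earlier work are in
order:

\begin{itemize}
\item Corollary \ref{cor} replaces the constant ratios of \cite{HO,BCD} with
$1-\epsilon$, and the exponent in the gate count does not depend on
$\epsilon$. However, the protocol is obtained by a compactness argument,
which gives no bound on its length in terms of $\beta$ and $\epsilon$. Also,
Theorem \ref{main} does not assert closeness to $\rho_\beta$ in trace norm.

\item The large-$N$ equations are well known in physics, both in equilibrium
\cite{SY,MS} and out of it \cite{EKSS}. The limiting free energy and
spectral edge have recently been studied rigorously \cite{GPSZ,He}. We claim
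no novelty for the statement of Theorem \ref{eq}, and prove it to keep the
paper self-contained. For classical spin glasses, the large-$N$ limit of
alternating circuits is a spin--boson model \cite{Boul}, and the counterpart
of (a) for the Sherrington--Kirkpatrick model is the subject of \cite{OAI}.
These results concern commuting interactions and are not used here.

\item Section \ref{sec:traps} adapts the principle that passivity, or local
thermodynamic stability, forces the KMS condition \cite{PW,Sewell}. Local
minima under thermal perturbations were considered algorithmically in
\cite{CHPZ}. In general, a local minimum need not be a global one. For the
SYK model we exclude this possibility, because every protocol obeys
(\ref{SD}), which has only one thermal solution.
\end{itemize}

\subsection{Universal Bounds and Laplace Expansion of Complex-time
Correlations}\label{sec:bounds}

Fix $T>0$, $\beta\geq0$ and piecewise constant functions
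$a:[0,T]\to\{-1,0,1\}$ and $f:[0,T]\to\hh$ with $\|f(t)\|=1$. When $\beta>0$
we assume that there are no auxiliary modes and that $f\equiv\ee$, so that
$\omega_0=\tr$.

We use a totally ordered set of \emph{labels}. First come the labels $t^+$,
with $t\in(0,T)$ increasing, then the labels $t^-$, with $t$ decreasing, and
finally the labels $-i\tau$, with $\tau\in(0,\beta)$ increasing. Put
$|t^\pm|\doteq t$ and $|-i\tau|\doteq0$. Let $\mm$ be the complex measure
equal to $\mp ia(t)\dd t$ on the labels $t^\pm$ and to $-\dd\tau$ on the
labels $-i\tau$.

Let $\psi_j(z)$, with $j$ a site and $z$ a label, generate a Grassmann
algebra. We define a linear map $\mathbb{T}$ on it as follows. Write a
monomial with later labels to the left, keeping track of the sign, and
replace each $\psi_j(z)$ with $\B_j(f(|z|))$. For a polynomial $A$ in
$\psi_1,\ldots,\psi_N$, written without repeated factors, $A(z)$ is the same
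polynomial in the $\psi_j(z)$. Define
\[
\av{X}\doteq\frac{\mathbb{E}\,\omega_0\big(\mathbb{T}
\big[X\exp\int H(z)\mm(\dd z)\big]\big)}{\mathbb{E}\,\omega_0(\e^{-\beta H})}.
\]
The exponential stands for its power series. At fixed $N$, this series is
dominated by $\exp(C\sum_I|g_I|)$, which justifies the termwise operations
below. Let $V$ solve $\dot V(t)=-ia(t)\mathbb{T}[H(t^+)]V(t)$, $V(0)=1$. For
a monomial $X$, summation of the Dyson series shows that the operator inside
$\omega_0$ is
\begin{equation}
\pm\,\e^{-(\beta-\tau_1)H}\psi_{j_1}\e^{-(\tau_1-\tau_2)H}\cdots
\psi_{j_k}\e^{-\tau_kH}\,W. \label{resum}
\end{equation}
Here, $\tau_1\geq\cdots\geq\tau_k$ come from the imaginary labels of $X$,
and $W$ is the ordered product of the unitaries $V(t)^*\B_j(f(t))V(t)$
associated with its labels $t^\pm$.

\begin{lemma}\label{had}\mbox{}\newline
Every product $X$ of generators satisfies $|\av{X}|\leq1$, whatever its
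degree.
\end{lemma}

\begin{proof}
For $\beta=0$, (\ref{resum}) is unitary. For $\beta>0$ we argue as in
\cite[Lemma 2.5 and Corollary 4.2]{ABP}. Given unitaries $W_l$, consider
$|\tr(\e^{-\zeta_0H}W_0\cdots\e^{-\zeta_kH}W_k)|$ for $\re\zeta_l\geq0$ and
$\sum_l\re\zeta_l=\beta$. By the Hadamard three-line theorem, the logarithm
of its supremum over the imaginary parts is a convex function of the real
parts. These range over a simplex, at each vertex of which the supremum is
at most $\tr\e^{-\beta H}$.
\end{proof}

For a family of polynomials $F$, or integrals of polynomials, depending on
$N$ and on some labels, we write $F\simeq0$ if $\av{FX}\to0$ as
$N\to\infty$, uniformly in these labels and in the products $X$ of at most
$k$ generators, for every $k$. This relation is preserved by integration
over labels and by multiplication with
\[
Q(z,z')\doteq\frac1N\sum_{j=1}^N\psi_j(z)\psi_j(z')=-Q(z',z).
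\]
Put $G_0(z,z')\doteq\omega_0(\mathbb{T}[\psi_1(z)\psi_1(z')])$. For
$j\in I$, write $\Gamma_I=i\psi_j\eta_{I,j}$, where $\eta_{I,j}$ is a
self-adjoint monomial on the sites $I\setminus\{j\}$. Then
\begin{equation}
\chi_j\doteq\sigma\sum_{I\ni j}g_I\eta_{I,j}=i[H,\psi_j],\qquad
H=\frac i{2q}\sum_{j=1}^N\psi_j\chi_j, \label{chi}
\end{equation}
and the terms of $H$ containing $\psi_j$ add up to $\frac i2\psi_j\chi_j$.

\begin{lemma}\label{dyson}\mbox{}\newline
For $z\neq z'$,
\begin{equation}
Q(z,z')\simeq G_0(z,z')+\frac14\iint G_0(z,x)\,Q(x,y)^{q-1}Q(y,z')\,
\mm(\dd x)\mm(\dd y). \label{D}
\end{equation}
\end{lemma}

\begin{proof}
Let $X$ be a product of at most $k$ generators, none of them at the site
$j$. Since $\omega_0$ is quasi-free, $\omega_0\circ\mathbb{T}$ maps a
product of distinct generators to the Pfaffian of its two-point functions.
These vanish between different sites. In every term of the power series, we
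expand the Pfaffian along the row of $\psi_j(z)$. After resummation,
\begin{equation}
\av{\psi_j(z)\psi_j(z')X}=G_0(z,z')\av{X}
+\frac i2\int G_0(z,x)\av{\chi_j(x)\psi_j(z')X}\,\mm(\dd x). \label{row}
\end{equation}
Gaussian integration by parts replaces the factor $g_I$ in $\chi_j(x)$ with
$\frac\sigma2\int\Gamma_I(y)\mm(\dd y)$. Because $\eta_{I,j}$ is
self-adjoint,
$\eta_{I,j}(x)\eta_{I,j}(y)=\prod_{l\in I\setminus\{j\}}\psi_l(x)\psi_l(y)$.
On the other hand,
$Q(x,y)^{q-1}=\sigma^2\sum_{|J|=q-1}\prod_{l\in J}\psi_l(x)\psi_l(y)$, and
the terms with $j\in J$ vanish upon multiplication with $\psi_j(y)$. As
$\eta_{I,j}$ is odd, we get, for every monomial $Y$,
\begin{equation}
\av{\chi_j(x)Y}=-\frac i2\int\av{Q(x,y)^{q-1}\psi_j(y)Y}\,\mm(\dd y).
\label{ibp}
\end{equation}
Insert (\ref{ibp}) into (\ref{row}) and average over $j$. By Lemma
\ref{had}, the sites occurring in $X$ cause an error $\mathcal{O}(k/N)$.
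\end{proof}

\begin{lemma}\label{causal}\mbox{}\newline
For $|z|<t$, $D(t,z)\doteq Q(t^+,z)-Q(t^-,z)\simeq0$.
\end{lemma}

\begin{proof}
Subtract (\ref{D}) at $(t^-,z)$ from (\ref{D}) at $(t^+,z)$. Since
$G_0(t^+,x)=G_0(t^-,x)$ for $|x|<t$, only the part $|x|>t$ of the double
integral remains. Outside a null set, $s\doteq\max\{|x|,|y|\}>t$ is attained
by exactly one of the two variables. We pair the contributions in which this
variable equals $s^+$ and $s^-$. They have opposite weights under $\mm$ and
the same factors $G_0$. By telescoping, their sum consists of at most $q$
terms, each with one factor $D(s,\cdot)$ and $q-1$ factors $Q$.

Let $d_{k,N}$ be the supremum of $\e^{\lambda t}|\av{D(t,z)X}|$ over $|z|<t$
and products $X$ of at most $k$ generators. We have shown that
\[
d_{k,N}\leq C\lambda^{-1}d_{k+2q,N}+o(1),\qquad N\to\infty,
\]
where $C$ depends only on $q,T,\beta$. By Lemma \ref{had},
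$d\doteq\sup_k\limsup_Nd_{k,N}$ is finite. For $\lambda=2C$ we find
$d\leq d/2$, that is, $d=0$.
\end{proof}

\section{Large-$N$ Dynamics of Protocols}\label{sec:dyn}

\noindent\underline{(i):} Let $\mathcal{H}_0$ be the complexification of
$\hh$, with the scalar product determined by
$\langle\varphi,\varphi'\rangle\doteq\omega_0(\B_1(\varphi)\B_1(\varphi'))$
for $\varphi,\varphi'\in\hh$. Scalar products are antilinear on the left.
Thus $\langle v_k,v_k'\rangle=i(1-2n_k)$, while all other pairs of distinct
basis vectors are orthogonal. Let $\mathcal{H}$ be the direct sum, over all
finite rooted planar trees whose inner vertices have $q-1$ children, of the
tensor product of one copy of $\mathcal{H}_0$ per leaf. Removing the root
gives the identification
\[
\mathcal{H}=\mathcal{H}_0\oplus\mathcal{H}^{\otimes(q-1)}.
\]
We regard $\mathcal{R}\doteq\hh\oplus\mathcal{H}^{\otimes(q-1)}
\subset\mathcal{H}$ as a real Hilbert space, with
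$(\cdot,\cdot)\doteq\re\langle\cdot,\cdot\rangle$. For
$\xi,\xi'\in\mathcal{R}$, define the antisymmetric operator
$(\xi\wedge\xi')\varphi\doteq(\xi',\varphi)\xi-(\xi,\varphi)\xi'$.

\pt{(ii)} To a protocol we associate an orthogonal operator $O$ on
$\mathcal{R}$, starting from $O=1$. The pulse $\xi$ replaces $O$ with
$O\exp(\xi\wedge\ee)$. The evolution $\e^{-itH}$ acts by the time-$t$ flow of
\begin{equation}
\dot O=O\,(\chi\wedge\ee),\qquad
\chi=\chi(O)\doteq(O\ee)^{\otimes(q-1)}. \label{ode}
\end{equation}
This polynomial vector field preserves orthogonality. On the orthogonal
group, it is Lipschitz in operator norm with a constant depending only on
$q$. In particular, the flow is global.

\pt{(iii)} With $O$ the operator at the end of $P$ and
$\mu_k\doteq\ln((1-n_k)/n_k)$, put
$n_k'\doteq\frac12(1-\im\langle Ov_k,Ov_k'\rangle)$ and
\begin{equation}
\mathsf{E}(P)\doteq-\frac1{2q}\im\langle O\ee,O\chi\rangle,\qquad
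\mathsf{S}(P)\doteq-\sum_{k=1}^r\mu_k(n_k'-n_k). \label{ES}
\end{equation}

\begin{theorem}\label{dyn}\mbox{}\newline
For every protocol $P$,
\[
\lim_{N\to\infty}\mathbb{E}\Tr\rho_P\Big(\frac HN-\mathsf{E}(P)\Big)^2=0,
\qquad
\liminf_{N\to\infty}\frac{\mathbb{E}\,S(\rho_P)}N\geq\frac{\ln2}2+\mathsf{S}(P).
\]
In particular, $\mathsf{S}(P)\leq0$, and appending an evolution to $P$ does
not change $\mathsf{E}$. If $P_\theta$ is $P$ followed by the pulse
$\theta\xi$, and $O$ is the operator of $P_\theta$, then
\begin{equation}
\frac{\dd}{\dd\theta}\mathsf{E}(P_\theta)=-\frac12\im\langle O\xi,O\chi\rangle.
\label{power}
\end{equation}
\end{theorem}

\begin{proof}
We compare the protocol with a quasi-free model on a single site, in five
steps.

\pt{Step 1} We pass to the interaction picture with respect to the pulses.
On a clock $t\in[0,T]$, pulses are instantaneous, while $\e^{-isH}$ takes
the time $|s|$, during which $a=\operatorname{sgn}s$. If $U$ is the pulse
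$\xi$, then $U^*\B_j(\varphi)U=\B_j(\exp(\xi\wedge\ee)\varphi)$. Let $R(t)$
be the product of these rotations up to time $t$, earlier ones on the left,
and $f(t)\doteq R(t)\ee$. The Heisenberg evolution of $\B_j(\varphi)$ is
then $V(t)^*\B_j(R(t)\varphi)V(t)$.

To observe the final state, we append idle intervals, with $a=0$, on which
$f$ takes the values $R\ee$, $Rv_k'$ and $Rv_k$. Here, $R$ is the final
rotation. We apply Section \ref{sec:bounds} to these data, with $\beta=0$.

The rotations fix $\mathcal{H}^{\otimes(q-1)}$ pointwise. Hence
$O(t)=\tilde O(t)R(t)$, where $\tilde O$ is continuous and
\[
\partial_t\tilde O=a\,\tilde O\,(\chi\wedge f),\qquad
u(t)\doteq\tilde O(t)f(t),\qquad\chi(t)=u(t)^{\otimes(q-1)}.
\]
For $z$ later than $z'$, put
$\mathsf{G}(z,z')=-\mathsf{G}(z',z)\doteq\langle u(|z|),u(|z'|)\rangle$.

\pt{Step 2} On the fermionic Fock space over $\mathcal{H}$, let
$\B(\varphi)$ be the sum of the creation and annihilation operators of
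$\varphi\in\mathcal{R}$. The vacuum is quasi-free, with two-point function
$\langle\varphi,\varphi'\rangle$. The Hamiltonian
$\frac i2a(t)\B(f(t))\B(\chi(t))$ evolves $\B(\varphi)$ into
$\B(\tilde O(t)\varphi)$. So $\mathsf{G}$ is the ordered two-point function
of $\B(f)$ in this model. Without interaction, the ordered two-point
functions of $\B(f)$ and $\B(\chi)$ are $G_0$ and $\mathsf{G}^{q-1}$,
because $q-1$ is odd, and the mixed one vanishes.

Expanding Pfaffians along the row of $\B(f)$ gives (\ref{row}) for this
model. Expanding along the row of $\B(\chi)$ gives (\ref{ibp}), with
$\mathsf{G}^{q-1}$ in place of $Q^{q-1}$, when $Y$ is a field $\B(\varphi)$
with $\varphi\in\hh$. Thus $\mathsf{G}$ satisfies (\ref{D}) with equality.
The second expansion, applied at the final time, also yields
\begin{equation}
\im\langle O\varphi,O\chi\rangle=-\int_0^Ta(s)
\im\big[\langle O\varphi,u(s)\rangle\langle O\ee,u(s)\rangle^{q-1}\big]\dd s,
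\qquad\varphi\in\hh. \label{id}
\end{equation}
In particular, for any label $z=t^+$ in the idle interval where $f=R\ee$,
\begin{equation}
\mathsf{E}(P)=\frac1{2q}\int_0^Ta(s)\im\big[\langle O\ee,u(s)\rangle^q\big]\dd s
=\frac1{4q}\int\mathsf{G}(z,y)^q\,\mm(\dd y). \label{energy}
\end{equation}
In the first integral, a final pulse $\theta\xi$ changes only $O\ee$, and
$\partial_\theta O\ee=O\xi$. Together with (\ref{id}), this proves
(\ref{power}).

\pt{Step 3} We claim that $Q(z,z')\simeq\mathsf{G}(z,z')$ for $|z|\neq|z'|$.
By antisymmetry, assume that $t\doteq|z|>s\doteq|z'|$. By Lemma \ref{causal}
and the pairing used in its proof, the region $\max\{|x|,|y|\}>t$ can be
dropped from (\ref{D}). For $\mathsf{G}$, this region contributes exactly
zero. Let
\[
w(x,y)\doteq\exp\big(\lambda\max\{x,y\}+\kappa\min\{x,y\}\big),
\qquad\lambda,\kappa\geq1,
\]
and let $M_{k,N}$ be the supremum of
$|\av{(Q-\mathsf{G})(z,z')X}|/w(|z|,|z'|)$ over $|z|\neq|z'|$ and products
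$X$ of at most $k$ generators. We subtract the two equations and telescope,
using $|\mathsf{G}|\leq1$:
\begin{align*}
|\av{(Q-\mathsf{G})(z,z')X}|
&\leq CM_{k+2q,N}\Big(\int_0^t\!\!\int_0^tw(x,y)\,\dd x\,\dd y
+\int_0^tw(y,s)\,\dd y\Big)+o(1)\\
&\leq C'M_{k+2q,N}\Big(\frac{\e^{\kappa T}}\lambda+\frac1\kappa\Big)w(t,s)+o(1).
\end{align*}
The constants depend only on $q$ and $T$. Choose first $\kappa$ and then
$\lambda$ so large that $M_{k,N}\leq\frac12M_{k+2q,N}+o(1)$. By Lemma
\ref{had}, $\sup_k\limsup_NM_{k,N}$ is finite, and hence zero.

\pt{Step 4} We have $\sigma^2\sum_I\Gamma_I(z)\Gamma_I(y)=\frac NqQ(z,y)^q$.
For two distinct labels $z,z'$ as in (\ref{energy}), Gaussian integration by
parts gives
\begin{align*}
\frac{\av{H(z)}}N&=\frac1{4q}\int\av{Q(z,y)^q}\,\mm(\dd y),\\
\frac{\av{H(z)H(z')}}{N^2}&=\frac{\av{Q(z,z')^q}}{4qN}
+\frac1{16q^2}\iint\av{Q(z,y)^qQ(z',y')^q}\,\mm(\dd y)\mm(\dd y').
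\end{align*}
The left-hand sides are $\mathbb{E}\Tr\rho_PH/N$ and
$\mathbb{E}\Tr\rho_PH^2/N^2$. By Step 3 and (\ref{energy}), they converge to
$\mathsf{E}(P)$ and $\mathsf{E}(P)^2$.

\pt{Step 5} The entropy bound is Landauer's principle, cf.\ \cite{RW}. Since
$N$ is even, the total Hilbert space is the tensor product of the spaces of
the system and of the auxiliary modes. Let $\alpha$ and $\alpha'$ be the
initial and final density matrices of the modes. Unitarity, subadditivity of
the entropy and $S(\alpha'|\alpha)\geq0$ imply that
\[
\frac N2\ln2+S(\alpha)\leq S(\rho_P)+S(\alpha')
\leq S(\rho_P)-\Tr\alpha'\ln\alpha
=S(\rho_P)+S(\alpha)+\sum_{j,k}\mu_k(n_{jk}'-n_k),
\]
where the $n'_{jk}$ are the final mean occupation numbers. By Step 3 for
labels in the idle intervals, $N^{-1}\sum_j\mathbb{E}\,n_{jk}'\to n_k'$.
\end{proof}

\section{Large-$N$ Equilibrium}\label{sec:eq}

\begin{theorem}\label{eq}\mbox{}\newline
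For every $\beta>0$, a thermal solution exists, and
$N^{-1}\ln\mathbb{E}\tr\e^{-\beta H}\to p(\beta)$ as $N\to\infty$.
\end{theorem}

\begin{proof}
We now apply Section \ref{sec:bounds} with $\beta>0$. Define
\[
\langle A\rangle\doteq
\frac{\mathbb{E}\tr(\e^{-\beta H}A)}{\mathbb{E}\tr\e^{-\beta H}},\qquad
\psi_j[t]\doteq\e^{itH}\psi_j\e^{-itH},\qquad
\hat Q(t,s)\doteq\frac1N\sum_{j=1}^N\psi_j[t]\psi_j[s].
\]
In (\ref{resum}), the generator $\psi_j(c^\pm)$ becomes $\psi_j[\int_0^ca]$.
By choosing $T$ and $a$, we can make $\int_0^ca$ visit any finite list of
times, in any order, at distinct clock times $c$.

\pt{Step 1} A \emph{word} is the average over $j_1,\ldots,j_m$ of a product
of $2m$ operators $\psi_{j_l}[t]$ in which each index occurs twice. In the
expectation of a word, neighbors with different indices anticommute up to
$o(1)$.

Indeed, consider the word $Y_1\psi_l[s]\psi_j[t]Y_2$. We assign increasing
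clock times to the factors of $Y_1$ from left to right, then to those of
$Y_2$ from right to left, then to $\psi_j[t]$, and finally to $\psi_l[s]$.
We put $Y_1$ on the branch $-$, and $Y_2$ and $\psi_l[s]$ on the branch $+$.
Moving $\psi_j[t]$ from the branch $+$ to the branch $-$ turns
$Y_1\psi_l[s]\psi_j[t]Y_2$ into $-Y_1\psi_j[t]\psi_l[s]Y_2$. The other
factor with index $j$ has an earlier clock time, so Lemma \ref{causal}
applies.

\pt{Step 2} By (\ref{chi}), (\ref{ibp}) and Lemma \ref{had}, expectations of
words are locally Lipschitz in their times, uniformly in $N$. Every sequence
of sizes therefore has a subsequence along which all of them converge. The
operators $\hat Q(t,s)=\hat Q(s,t)^*$ are contractions, and they commute in
the limit, by Step 1. The GNS construction and the spectral theorem give
random variables $G(t,s)$, $|G(t,s)|\leq1$, whose joint moments are the
limiting expectations of the products of the $\hat Q(t,s)$. We denote their
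expectation by $\mathbf{E}$. The matrices $(G(t_k,t_l))_{k,l}$ are almost
surely positive semidefinite, with unit diagonal.

Two Gaussian integrations by parts and Lemma \ref{had} show that
\begin{equation}
\langle\chi_j^2\rangle\leq1+\beta^2/4. \label{second}
\end{equation}
Hence the pseudometric $\varrho(t,s)\doteq(2-2\re G(t,s))^{1/2}$ obeys
$\mathbf{E}\varrho(t,s)^2\leq C(t-s)^2$. As
$|G(t,s)-G(t',s)|\leq\varrho(t,t')$, Kolmogorov's chaining argument provides
a continuous version of $G$.

\pt{Step 3} Let $\vartheta$ be an entire function whose Fourier transform is
smooth and compactly supported. With $A[t]\doteq\e^{itH}A\e^{-itH}$, the KMS
condition reads
\[
\int\vartheta(t)\langle A'A[t]\rangle\,\dd t
=\int\vartheta(t+i\beta)\langle A[t]A'\rangle\,\dd t.
\]
Let $X$ be a product of operators $\hat Q$, and $X(G)$ the corresponding
product of values of $G$. First take $A'=X$ and $A=\hat Q(s,s')$. In the
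limit, the bounded function $t\mapsto\mathbf{E}[X(G)G(s+t,s'+t)]$ integrates
to zero against each $\vartheta(t)-\vartheta(t+i\beta)$. Its Fourier
transform is thus supported at the origin, and the function is constant.
Since $X$ is arbitrary, $G$ is almost surely stationary. By Bochner's
theorem, $G(t,s)=\int\e^{-i\omega(t-s)}\nu(\dd\omega)$ for a random
probability measure $\nu$.

Next take $A'=X\psi_j$ and $A=\psi_j$, and average over $j$. Step 1 yields
\[
\int\vartheta(t)G(0,t)\,\dd t=\int\vartheta(t+i\beta)G(t,0)\,\dd t
\]
almost surely. This is (\ref{KMS}).

\pt{Step 4} Let $0<s<t$. Choose $a=1$ on $[0,t]$ and represent $X$ at later
clock times. We subtract (\ref{D}) at $(t^+,s^-)$ from (\ref{D}) at
$(t^+,s^+)$:
\[
Q(t^+,s^+)-Q(t^+,s^-)\simeq2+\frac14\iint G_0(t^+,x)Q(x,y)^{q-1}
\big[Q(y,s^+)-Q(y,s^-)\big]\mm(\dd x)\mm(\dd y).
\]
We use Lemma \ref{causal} three times. The bracket is negligible for
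$|y|<s$. If $|y|>\max\{s,|x|\}$, the two branches of $y$ cancel. If
$|x|>\max\{t,|y|\}$, the two branches of $x$ cancel. What remains is the
region $s<|y|<|x|<t$, which contains no imaginary labels.

There, after multiplication with $X$, all terms are words, up to an error
$\mathcal{O}(1/N)$ from coinciding indices. Their limits are computed by
Step 1. The left-hand side becomes $2\re G(t,s)$ and the bracket becomes
$2\re G(|y|,s)$. The sum over the branches of $x$ gives the factor $-2i$,
and that over the branches of $y$ gives $-2i\re[G(|x|,|y|)^{q-1}]$. As $X$
is arbitrary, $G$ solves (\ref{SD}) almost surely.

\pt{Step 5} Thus $\nu$ is a thermal solution. By Lemma \ref{unique}, it is
deterministic and independent of the subsequence. Write
$\langle\hat Q(t,0)\rangle=\int\e^{-i\omega t}\nu_N(\dd\omega)$. Then
$\nu_N\to\nu_\beta$ weakly, with second moments bounded by (\ref{second}).
By (\ref{chi}),
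\[
-\partial_\beta\,\frac1N\ln\mathbb{E}\tr\e^{-\beta H}
=\frac{\langle H\rangle}N=-\frac1{2q}\int\omega\,\nu_N(\dd\omega)
\longrightarrow E_\beta.
\]
We integrate over $\beta$, using (\ref{second}) for domination.
\end{proof}

\section{Absence of Traps}\label{sec:traps}

\noindent\underline{(i):} Given a protocol $P$, let $O_t$, $t\in\mathbb{R}$,
be the solution of (\ref{ode}) which starts at its final operator. In this
section,
\[
u(t)\doteq O_t\ee,\qquad\chi(t)\doteq u(t)^{\otimes(q-1)},\qquad
G_P(t,s)\doteq\langle u(t),u(s)\rangle.
\]
We have $\dot u=O_t\chi(t)$, so that $\|u\|=\|\dot u\|=1$ and
$\|\ddot u\|\leq q$. Therefore, the closure $\mathfrak{K}$ of the set of all
$G_P$ in $C^1_{\mathrm{loc}}(\mathbb{R}^2)$ is compact. The continuous
function $\mathsf{E}(G)\doteq-\frac1{2q}\im\partial_2G(0,0)$ satisfies
$\mathsf{E}(G_P)=\mathsf{E}(P)$.

Every $G\in\mathfrak{K}$ solves (\ref{SD}). Indeed, by (\ref{ode}),
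\[
\dot u(t)=O_s\chi(t)-\int_s^t(\chi(y),\chi(t))\,u(y)\,\dd y.
\]
Take the real scalar product with $u(s)$, note that
$(O_s\chi(t),O_s\ee)=0$, and integrate over $t$.

\pt{(ii)} A \emph{move} $M$ consists of $n\in(0,1)$ and a list
$(t_1,\zeta_1),\ldots,(t_m,\zeta_m)\in\mathbb{R}\times\mathbb{C}$. For
$\lambda>0$, the protocol $P^{M,\lambda}$ is defined as follows. We add a
new mode $v,v'$ with occupation probability $n$, and run $P$. Then, for
$k=1,\ldots,m$, we evolve for the time $t_k-t_{k-1}$, where $t_0\doteq0$,
and apply the pulse $\lambda\xi_k$, where
$\xi_k\doteq(\re\zeta_k)v+(\im\zeta_k)v'$. Put $\mu\doteq\ln((1-n)/n)$ and
\[
Y_{kl}\doteq\langle\xi_k,\xi_l\rangle
=(1-n)\bar\zeta_k\zeta_l+n\zeta_k\bar\zeta_l.
\]
For $G\in\mathfrak{K}$, define
\[
\mathcal{D}_M(G)\doteq
-\frac\beta2\sideset{}{'}\sum_{l\leq k}\im\big[Y_{kl}\,\partial_1G(t_k,t_l)\big]
+\frac\mu4\sum_{k,l}\big[(1-n)\bar\zeta_k\zeta_l-n\zeta_k\bar\zeta_l\big]G(t_k,t_l).
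\]
The prime means that the terms with $l=k$ have weight $1/2$.

\begin{lemma}\label{resp}\mbox{}\newline
Let $\mathsf{F}_\beta\doteq\mathsf{S}-\beta\mathsf{E}$. For every move $M$,
as $\lambda\to0$,
\[
\mathsf{F}_\beta(P^{M,\lambda})
=\mathsf{F}_\beta(P)-\lambda^2\mathcal{D}_M(G_P)+\mathcal{O}(\lambda^3),
\]
uniformly over all protocols $P$.
\end{lemma}

\begin{proof}
Adding the mode enlarges $\mathcal{R}$, and $O_t$ extends by the identity.
The real plane $\mathfrak{f}$ spanned by $v,v'$ is orthogonal to its
complement in $\mathcal{R}$ also for $\langle\cdot,\cdot\rangle$. Let $O$ be
the operator reached when the $k$th pulse has been performed up to the
strength $\theta\in[0,\lambda]$. The Lipschitz constant of (\ref{ode})
depends only on $q$, so $O=O_{t_k}+\mathcal{O}(\lambda)$ uniformly in $P$.
All errors below inherit this uniformity.

For $\varphi\in\mathfrak{f}$, the vector $O\varphi$ is constant during
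evolutions, and its derivative during the $l$th pulse is
$-(\xi_l,\varphi)O\ee$. With $\theta_l\doteq\lambda$ for $l<k$ and
$\theta_k\doteq\theta$, it follows that
\begin{equation}
O\varphi=\varphi-\sum_{l\leq k}\theta_l(\xi_l,\varphi)u(t_l)
+\mathcal{O}(\lambda^2). \label{first}
\end{equation}
Now, $O\chi=\dot u(t_k)+\mathcal{O}(\lambda)$ and $(O\varphi,O\chi)=0$. By
(\ref{first}), the component of $O\chi$ in $\mathfrak{f}$ is therefore
$\sum_{l\leq k}\theta_l(u(t_l),\dot u(t_k))\xi_l+\mathcal{O}(\lambda^2)$.
Using (\ref{first}) once more,
\begin{align*}
\im\langle O\xi_k,O\chi\rangle
&=\sum_{l\leq k}\theta_l\Big[(u(t_l),\dot u(t_k))\im Y_{kl}
-\re Y_{kl}\im\langle u(t_l),\dot u(t_k)\rangle\Big]+\mathcal{O}(\lambda^2)\\
&=\sum_{l\leq k}\theta_l\im\big[Y_{kl}\,\partial_1G_P(t_k,t_l)\big]
+\mathcal{O}(\lambda^2).
\end{align*}
We insert this into (\ref{power}), integrate over $\theta$ and sum over $k$.
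Since evolutions conserve $\mathsf{E}$, the change of $\beta\mathsf{E}$ is
$\lambda^2$ times the first term of $\mathcal{D}_M(G_P)$, up to
$\mathcal{O}(\lambda^3)$.

The move does not affect the occupation numbers of the old modes. At its
end, write $Ov=\varphi+\phi$ and $Ov'=\varphi'+\phi'$ with
$\varphi,\varphi'\in\mathfrak{f}$ and $\phi,\phi'\perp\mathfrak{f}$. Then
$\im\langle\varphi,\varphi'\rangle=(1-2n)\det(\varphi,\varphi')$. Because
$Ov,Ov'$ are orthonormal in $\mathcal{R}$, the Gram matrix of
$\varphi,\varphi'$ gives
$\det(\varphi,\varphi')=1-\frac12(\|\phi\|^2+\|\phi'\|^2)+\mathcal{O}(\lambda^4)$.
Consequently,
\[
n'-n=\frac14\Big[(1-n)\|\phi+i\phi'\|^2-n\|\phi-i\phi'\|^2\Big]
+\mathcal{O}(\lambda^4).
\]
By (\ref{first}),
$\phi+i\phi'=-\lambda\sum_l\zeta_lu(t_l)+\mathcal{O}(\lambda^2)$, and
likewise for $\phi-i\phi'$ with $\bar\zeta_l$. Thus $\mu(n'-n)$ is
$\lambda^2$ times the second term of $\mathcal{D}_M(G_P)$, up to
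$\mathcal{O}(\lambda^3)$.
\end{proof}

\begin{theorem}\label{traps}\mbox{}\newline
For all $\beta,\epsilon>0$, there are finitely many moves and constants
$\lambda,\delta>0$ with the following property. If a protocol $P$ satisfies
$|\mathsf{E}(P)-E_\beta|\geq\epsilon$, then
$\mathsf{F}_\beta(P^{M,\lambda})\geq\mathsf{F}_\beta(P)+\delta$ for one of
these moves $M$.
\end{theorem}

\begin{proof}
Suppose first that $G\in\mathfrak{K}$ satisfies $\mathcal{D}_M(G)\geq0$ for
all moves. In Steps 1 and 2 we show that $G$ is the thermal solution.

\pt{Step 1} Take the list $(s,\zeta'),(t,\zeta),(s,-\zeta'),(t,-\zeta)$. The
second term of $\mathcal{D}_M$ vanishes. In the first one, the pairs $(k,l)$
with $k-l$ even cancel, as do the pairs $(2,1)$ and $(4,1)$. Since
$\partial_1G(s,t)=\overline{\partial_2G(t,s)}$, the pairs $(4,3)$ and
$(3,2)$ give
\[
\mathcal{D}_M(G)=-\frac\beta2\im\big[Y_{21}(\partial_1+\partial_2)G(t,s)\big].
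\]
For $n\neq1/2$, $Y_{21}$ can be any complex number. Hence
$(\partial_1+\partial_2)G=0$. By Bochner's theorem,
$G(t,s)=\int\e^{-i\omega(t-s)}\nu(\dd\omega)$ for a probability measure
$\nu$, which has second moment $1$ by (\ref{SD}).

\pt{Step 2} For such $G$, the terms of the primed sum are symmetric in
$k,l$. With $\hat\zeta(\omega)\doteq\sum_l\zeta_l\e^{i\omega t_l}$ and
$\check\nu(\dd\omega)\doteq\nu(-\dd\omega)$, we obtain
\[
4\mathcal{D}_M(G)=\int|\hat\zeta(\omega)|^2(\beta\omega+\mu)
\big[(1-n)\nu-n\check\nu\big](\dd\omega).
\]
Trigonometric polynomials are dense in the $L^2$-space of any finite measure
on $\mathbb{R}$. So $(\beta\omega+\mu)(\e^\mu\nu-\check\nu)$ is a positive
measure for every $\mu\in\mathbb{R}$. In other words,
$\check\nu\leq\e^\mu\nu$ on $\{\omega:\mu>-\beta\omega\}$ and
$\check\nu\geq\e^\mu\nu$ on $\{\omega:\mu<-\beta\omega\}$. We take densities
with respect to $\nu+\check\nu$ and let rational numbers $\mu$ approach
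$-\beta\omega$ from both sides. This yields (\ref{KMS}). By Lemma
\ref{unique}, $\nu=\nu_\beta$, and so $\mathsf{E}(G)=E_\beta$.

\pt{Step 3} It follows that the open sets $\{\mathcal{D}_M<0\}$ cover the
compact set $\{G\in\mathfrak{K}:|\mathsf{E}(G)-E_\beta|\geq\epsilon\}$.
Choose a finite subcover. On this set, the minimum of the corresponding
functions $\mathcal{D}_M$ is at most some $-c<0$. Lemma \ref{resp} gives the
assertion for small $\lambda$ and $\delta=c\lambda^2/2$.
\end{proof}

\begin{corollary}\label{opt}\mbox{}\newline
For every $\beta>0$, $\sup_P\{\mathsf{S}(P)-\beta\mathsf{E}(P)\}=p(\beta)$.
\end{corollary}

\begin{proof}
Denote the supremum by $\Phi(\beta)$, $\beta\geq0$. We have
$\mathsf{S}\leq0$ and $|\mathsf{E}|\leq1/(2q)$, and the empty protocol has
$\mathsf{S}=0$. Thus $\Phi$ is convex and Lipschitz, with $\Phi(0)=0$. Let
$(P_k)$ be a maximizing sequence at $\beta>0$. Theorem \ref{traps} forces
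$\mathsf{E}(P_k)\to E_\beta$. Hence, for all $b\geq0$,
\[
\Phi(b)\geq\lim_{k\to\infty}\mathsf{F}_b(P_k)=\Phi(\beta)-(b-\beta)E_\beta.
\]
So $\Phi'(\beta)=-E_\beta$ for almost every $\beta$, which gives $\Phi=p$.
\end{proof}

\section{Appendix: Uniqueness of Thermal Solutions}

\begin{lemma}\label{unique}\mbox{}\newline
For every $\beta>0$, there is at most one thermal solution.
\end{lemma}

\begin{proof}
Let $\nu$ be a thermal solution and $\tilde\nu$ its $(q-1)$-fold convolution
power, which also obeys (\ref{KMS}). For $\kappa>0$, the Laplace transforms
of $\re G(t,0)$ and $\re[G(t,0)^{q-1}]$ are
\[
c(\kappa)\doteq\int\frac{\kappa\,\nu(\dd\omega)}{\kappa^2+\omega^2}>0,\qquad
\gamma(\kappa)\doteq\int\frac{\kappa\,\tilde\nu(\dd\omega)}{\kappa^2+\omega^2}.
\]
Equation (\ref{SD}) says that $1/c(\kappa)=\kappa+\gamma(\kappa)$. By
(\ref{KMS}), the function
$\mathcal{G}(\tau)\doteq\int\e^{-\omega\tau}\nu(\dd\omega)$ is positive and
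bounded on $[0,\beta]$, and symmetric about $\beta/2$. The functions
$\sin(\kappa_l\tau)$, with $\kappa_l\doteq(2l+1)\pi/\beta$ and $l\geq0$,
form an orthogonal basis of the square-integrable functions with this
symmetry. Moreover, by (\ref{KMS}),
\[
\int_0^\beta\sin(\kappa_l\tau)\mathcal{G}(\tau)\,\dd\tau
=\int\frac{\kappa_l(1+\e^{-\beta\omega})}{\kappa_l^2+\omega^2}\,\nu(\dd\omega)
=2c(\kappa_l).
\]
The same identity holds with $\mathcal{G}^{q-1}$ and $\gamma$. For two
thermal solutions, $c_1-c_2=-c_1c_2(\gamma_1-\gamma_2)$, and Parseval's
identity gives
\[
\int_0^\beta(\mathcal{G}_1-\mathcal{G}_2)
(\mathcal{G}_1^{q-1}-\mathcal{G}_2^{q-1})\,\dd\tau
=-\frac8\beta\sum_{l\geq0}\big[c_1c_2(\gamma_1-\gamma_2)^2\big](\kappa_l)\leq0.
\]
The integrand on the left is nonnegative. Therefore
$\mathcal{G}_1=\mathcal{G}_2$, and so $\nu_1=\nu_2$.
\end{proof}

\end{document}
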